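\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}

\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\Z{{\mathbb Z}}
\def\rk{{\rm rk}}
\def\Ker{{\rm Ker}}
\def\trdeg{{\rm trdeg}}
\def\RC{{\rm RC}}
\def\Om{\Omega}
\def\sP{{\cal P}}
\def\sX{{\cal X}}
\def\bk{{\bf k}}

\title{Rational connectedness does not specialise\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

This paper concerns smooth families of rationally connected varieties.
A smooth, projective and connected variety over an algebraically closed
field is rationally connected if two general points lie on a rational
curve. It is rationally chain connected if they are joined by a chain of
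rational curves, and separably rationally connected if it contains a very
free rational curve. These notions go back to Campana \cite{Ca} and to
Koll\'ar, Miyaoka and Mori \cite{KMM}. In a smooth projective family
separable rational connectedness is an open condition, and rational chain
connectedness passes from the generic fibre to the special fibres. In
characteristic zero the three notions coincide, so that rational
connectedness is invariant under deformation, see \cite[Ch. IV.3]{Ko}.

In characteristic $p>0$ rational connectedness is not an open condition.
The Fermat quartic surface is unirational for $p\equiv 3\bmod 4$ by a
theorem of Shioda \cite{Shi}, whereas a general quartic surface is not
uniruled \cite{RW}. To our knowledge the opposite question has remained
open: {\it is a smooth specialisation of a rationally connected variety
rationally connected?} The curve through two general points may break in
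the limit, and without free curves there is no evident way to smooth the
resulting chain. The closest work that we know of compares rational
connectedness with stronger conditions. Shen \cite{Sh1} studied the
intermediate notion of free rational connectedness, and Waldron and
Witaszek \cite{WW} recently found a smooth Fano fourfold in characteristic
$2$ that is not separably rationally connected.

We show that the answer is negative for every $p$. Let $k$ be an
algebraically closed field of characteristic $p$, and let $m\geq 2$ and
$c\geq 1$. We construct a smooth projective family over a neighbourhood of
the origin in $\A^c_k$ whose fibre over the origin is not rationally
connected, while in every other geometric fibre $m$ general points lie on
a rational curve (Theorem \ref{main}). It follows that any closed subset
of an affine variety is the locus of fibres that fail to be rationally
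connected, for some smooth projective family over a neighbourhood of this
subset (Corollary \ref{closed}).

The fibres are complete intersections in $\P^{n-1}$. Following Cheng
\cite{Ch1}, we call a form $\sum a_{ij}x_ix_j^q$ a {\it $q$-bic}, where
$q>1$ is a power of $p$. Our equations include $r$ quadrics and $r$
$q$-bics. Here the ratio $n/r$ is fixed first, then $r$ is taken large,
and then $q$ is taken large. There are also $l$ further equations, of
degrees $p+1,\ p^2+1,\ldots,p^l+1$, where $l$ depends only on $n/r$. In
the special fibre they become a $p$-bic, a $p^2$-bic, and so on.

Section \ref{s1} deals with a general linear map $k^n\otimes k^n\to k^r$.
Its kernel meets the tensor product of two small subspaces in a space
whose dimension is at most linear in their dimensions. We derive two
consequences for decomposable tensors in the kernel over an extension of
$k$ (Propositions \ref{product} and \ref{quadric}).

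In Section \ref{s2} we prove that the linear span of a rational curve on
the intersection of the quadrics and the $q$-bics has dimension bounded in
terms of $n/r$, whatever the degree of the curve (Theorem \ref{span}).
Such a curve cannot lie on many $p^j$-bics with distinct $j$ unless one of
them contains its whole span. This gives a closed condition on the pairs
of points of the special fibre that lie on a rational curve (Corollary
\ref{notRC}).

Section \ref{s3} gives a sufficient condition for $m$ general points of a
complete intersection of $q$-bics and ordinary hypersurfaces to lie on a
rational curve (Proposition \ref{connect}). The condition holds outside a
closed set of large codimension (Proposition \ref{codim}). In Section
\ref{s4} we construct the families.

Several ingredients come from elsewhere. Rational curves on the Fermat
hypersurface of degree $q+1$ were studied by means of the Frobenius
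morphism by Shen \cite{Sh2}. Cheng \cite{Ch1,Ch2} showed that linear
spaces on varieties like ours are governed by the shape of the equations
rather than by their degrees, and Section \ref{s3} rests on this
principle. Frobenius descent over function fields is classical, see
\cite{Sa}, and Frobenius twists are used to obstruct unirationality by
Church \cite{Chu}. Comparing orders of magnitude of heights in an
ultrapower is in the spirit of Robinson and Roquette \cite{RR}; for
ultraproducts of Frobenius maps see Hrushovski \cite{Hr}. The passage from
products of spaces of functions to sumsets by means of a valuation is used
as in \cite{BCZ}.

\section{Bilinear maps with few relations} \label{s1}

Throughout the paper $k$ is an algebraically closed field of
characteristic $p>0$. Let $C$ and $R$ be positive integers.

\begin{defi}
A linear map $\Phi:k^n\otimes k^n\to k^r$ is {\rm $(C,R)$-sparse} if
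$$\dim\big(\Ker(\Phi)\cap(A\otimes B)\big)\leq C(\dim A+\dim B)$$
for all subspaces $A,\,B\subset k^n$ of dimension at most $R$.
\end{defi}

This is a first order condition on the coefficients of $\Phi$. Hence it is
preserved when $k$ is replaced by a larger algebraically closed field, and
it passes to ultraproducts.

\begin{lem} \label{generic}
If $n\leq Cr$ and $r>(2CR+1)R^2$, then the $(C,R)$-sparse maps form a
non-empty open subset of ${\rm Hom}(k^n\otimes k^n,k^r)$.
\end{lem}
{\em Proof} Fix $a,\,b\leq R$, and put $w=C(a+b)+1$. The triples $(A,B,W)$
with $\dim A=a$, $\dim B=b$, $W\subset A\otimes B$ and $\dim W=w$ form a
projective variety, possibly empty, of dimension at most $n(a+b)+wab$. The
vanishing of $\Phi$ on a given $W$ amounts to $wr$ independent linear
conditions. Thus the maps that vanish on some $W$ form a closed subset of
codimension at least
$$wr-n(a+b)-wab\ \geq\ r-(2CR+1)R^2\ >\ 0.$$
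The sparse maps are those outside these finitely many closed subsets. QED

\medskip

Let $M\subset\Om$ be fields, and let $x\in\Om^n$. We write $\rk_M(x)$ for
the dimension of the $M$-vector space spanned by the coordinates of $x$.
If $f_1,\ldots,f_d$ is a basis of this space, then $x=\sum f_iw_i$ with
linearly independent vectors $w_i\in M^n$. Their span $V_M(x)$ is the
smallest subspace $V\subset M^n$ such that $x\in V\otimes_M\Om$. For a
subfield $M'\subset M$ we have $\rk_{M'}(x)\geq\rk_M(x)$. Equality holds
if and only if $V_M(x)$ is defined over $M'$, that is, if and only if the
reduced echelon basis of $V_M(x)$ has entries in $M'$.

Recall that $\Om$ is {\it regular} over $M$ if it is linearly disjoint
from the algebraic closure $\overline M$ over $M$. In this case
$\rk_M(x)=\rk_{\overline M}(x)$. If $M$ is perfect and algebraically closed in
$\Om$, then $\Om$ is regular over $M$, see \cite[Ch. VIII, \S 4]{La}.

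\begin{prop} \label{product}
Let $\Phi$ be $(C,R)$-sparse, and let $d\geq 1$ be an integer such that
$(2Cd+1)d\leq R$. Let $\Om$ be a regular extension of a field
$M_0\supset k$, and let $M_1$ and $M_2$ be intermediate fields that are
linearly disjoint over $M_0$. Suppose that $x,\,y\in\Om^n$ satisfy
$$\Phi(x\otimes y)=0,\quad \rk_{M_1}(x)\leq d,\quad \rk_{M_2}(y)\leq d.$$
Then $\rk_{M_0}(x)\leq 2Cd^2$ or $\rk_{M_0}(y)\leq 2Cd^2$.
\end{prop}
{\em Proof} Put $g=2Cd+1$ and $F=\overline M_0$. Suppose that the
conclusion is false. Then $\rk_F(x)$ and $\rk_F(y)$ both exceed $(g-1)d$.

Consider $V_{M_1}(x)$ and $V_{M_2}(y)$ as points of Grassmannians, and let
$Z$ and $Z'$ be their loci over $F$. These are irreducible varieties.
Since $M_1$ and $M_2$ are algebraically independent over $M_0$, the pair
$(V_{M_1}(x),V_{M_2}(y))$ is a generic point of $Z\times_F Z'$.

Let $A,\,B\subset F^n$ be subspaces of dimension at most $(g-1)d$. The
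following condition on $(W,W')\in Z\times Z'$ is constructible and defined
over $F$:
\begin{equation}
\Ker(\Phi)\cap(W\otimes W')\ \not\subset\ A\otimes F^n+F^n\otimes B.
\label{cond}
\end{equation}
After extension of scalars $x$ is non-zero modulo $A$ and $y$ is non-zero
modulo $B$. Hence $x\otimes y$ is not in the right hand side of
(\ref{cond}). Thus (\ref{cond}) holds at the generic point of $Z\times Z'$,
and so it holds on a dense open subset.

For a point $(W_1,\ldots,W_g;W'_1,\ldots,W'_g)$ of $Z^g\times Z'^g$ put
$$A_i=W_1+\ldots+W_i,\quad B_j=W'_1+\ldots+W'_j,\quad A_0=B_0=0.$$
Let $D_{ij}$ be the constructible set of points for which $(W_i,W'_j)$
satisfies (\ref{cond}) with $A=A_{i-1}$ and $B=B_{j-1}$. For any fixed
values of the coordinates other than $W_i$ and $W'_j$, the corresponding
fibre of $D_{ij}$ is dense in $Z\times Z'$. Hence $D_{ij}$ is dense in the
irreducible variety $Z^g\times Z'^g$, and we can choose an $F$-point that
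lies in all the sets $D_{ij}$. We obtain tensors
$$T_{ij}\in\Ker(\Phi)\cap(W_i\otimes W'_j),\quad
T_{ij}\notin A_{i-1}\otimes F^n+F^n\otimes B_{j-1},\quad 1\leq i,j\leq g.$$
If $(i',j')$ precedes $(i,j)$ in the lexicographic order, then $T_{i'j'}$
belongs to $A_{i-1}\otimes F^n+F^n\otimes B_{j-1}$. Therefore the $g^2$
tensors $T_{ij}$ are linearly independent. They lie in $A_g\otimes B_g$,
where both factors have dimension at most $gd\leq R$. Since $\Phi$ is
sparse we get $g^2\leq 2Cgd$, contrary to the choice of $g$. QED

\medskip

The next proof uses Freiman's lemma \cite[Lemma 5.13]{TV}: if a finite set
${\cal A}\subset{\mathbb R}^D$ is not contained in an affine hyperplane,
then
\begin{equation}
|{\cal A}+{\cal A}|\geq (D+1)|{\cal A}|-D(D+1)/2. \label{freiman}
\end{equation}
We write $\trdeg_M(x)$ for the transcendence degree over $M$ of the field
$M(x)$ generated by the coordinates of $x$.

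\begin{prop} \label{quadric}
Let $\Psi$ be $(C,R)$-sparse, and let $\Om$ be a regular extension of a
field $M\supset k$. Suppose that $x\in\Om^n$ has a coordinate equal to
$1$, and that $\Psi(x\otimes x)=0$ and $\rk_M(x)\leq R$. Then
$\trdeg_M(x)<4C$.
\end{prop}
{\em Proof} Put $F=\overline M$, $d=\rk_M(x)$ and $D=\trdeg_M(x)$. We can
assume $D\geq 1$. Let $S$ be the $F$-vector space spanned by the
coordinates of $x$, so that $\dim S=d$. Let $S^2$ be the span of the
products of two elements of $S$. Then $\dim S^2=\rk_F(x\otimes x)$. The
space $V_F(x\otimes x)$ is contained in $\Ker(\Psi)$ and in
$V_F(x)\otimes V_F(x)$, hence
$$\dim S^2\leq 2Cd.$$

The algebra $F[S]$ is the coordinate ring of an affine variety of
dimension $D$. Choose a smooth $F$-point of this variety. As $S$ contains
$1$ and generates the coordinate ring, it contains a regular system of
parameters $t_1,\ldots,t_D$ at this point. We get an embedding
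$F[S]\subset F[[t_1,\ldots,t_D]]$. For a non-zero power series $f$ let
$v(f)\in\Z^D$ be the lexicographically smallest exponent occurring in $f$.
Then $v(ff')=v(f)+v(f')$, and the number of values of $v$ on the non-zero
elements of a finite-dimensional subspace equals the dimension of this
subspace.

The set ${\cal A}=v(S\setminus\{0\})$ has $d$ elements. It contains $0$
and the standard basis of $\Z^D$; in particular $d\geq D+1$. By
(\ref{freiman}) we have
$$2Cd\geq\dim S^2\geq|{\cal A}+{\cal A}|\geq(D+1)(d-D/2)>(D+1)d/2.$$
This gives $D<4C$. QED

\section{Rational curves on intersections of quadrics and $q$-bics}
\label{s2}

For a vector $x$ we denote by $x^{(q)}$ the vector of the $q$-th powers of
its coordinates. Given a positive integer $C$, define
\begin{equation}
d_0=1,\quad d_{i+1}=2Cd_i^2,\quad N=d_{4C}. \label{N}
\end{equation}

\begin{theo} \label{span}
Let $C$, $n$ and $r$ be positive integers. There exists $q_0$ with the
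following property. Let $q\geq q_0$ be a power of $p$, and let
$\Phi,\,\Psi:k^n\otimes k^n\to k^r$ be $(C,2N)$-sparse maps. Then every
$x\in k(u)^n$ such that
\begin{equation}
\Phi(x\otimes x^{(q)})=0,\quad \Psi(x\otimes x)=0 \label{eqs}
\end{equation}
satisfies $\rk_k(x)\leq N$.
\end{theo}

In other words, each rational curve on the subvariety of $\P^{n-1}$ given
by (\ref{eqs}) lies in a linear space of dimension less than $N$. It is
essential for us that $N$ depends only on $C$.

We first introduce the fields to which the results of Section \ref{s1}
will be applied. Let $P$ be the perfect closure of $k(u)$. It is the union
of the fields $k(u^e)$ for $e\in p^\Z$. For $f\in k(u^e)$ define $\deg f$
as $e$ times the degree of $f$ as a rational function of $u^e$, constants
having degree $0$. This does not depend on $e$. The degrees of $f+f'$ and
of $ff'$ are at most $\deg f+\deg f'$. We also have $\deg f^p=p\deg f$,
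and $\deg f^{-1}=\deg f$ for $f\not=0$.

Fix a sequence $q=(q_\nu)$ of powers of $p$ tending to infinity, and a
non-principal ultrafilter on the set of indices $\nu$. The words `almost
all $\nu$' refer to this ultrafilter. Let $\bk\subset\Om$ be the
ultrapowers of $k$ and of $P$. The field $\bk$ is algebraically closed,
and $\sigma:(f_\nu)\mapsto(f_\nu^{q_\nu})$ is an automorphism of $\Om$.

Let $e=(e_\nu)$ be a sequence in $p^\Z$, and let $h=(h_\nu)$ be a sequence
of positive real numbers. Define $M(e,h)$ as the set of $f=(f_\nu)\in\Om$
for which there is a power $a\geq 1$ of $p$, independent of $\nu$, such
that
$$f_\nu\in k(u^{e_\nu/a})\quad\hbox{and}\quad \deg f_\nu\leq ah_\nu
\quad\hbox{for almost all }\nu.$$
By the above properties of the degree, $M(e,h)$ is a perfect subfield of
$\Om$ containing $\bk$. Multiplying sequences termwise, we have
\begin{equation}
\sigma\big(M(e,h)\big)=M(qe,qh). \label{shift}
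\end{equation}

\begin{lem} \label{regular}
The field $M(e,h)$ is algebraically closed in $\Om$, so that $\Om$ is
regular over $M(e,h)$.
\end{lem}
{\em Proof} Let $f\in\Om$ be algebraic over the perfect field $M(e,h)$.
Then $f$ is a root of a monic polynomial with non-zero discriminant and
coefficients $b_i\in M(e,h)$. Choose $a$ that works for all the $b_i$. For
almost all $\nu$ the element $f_\nu$ is separable over $k(u^{e_\nu/a})$.
It lies in this field because $P$ is purely inseparable over it. At each
pole of $f_\nu$ one of the $b_{i,\nu}$ has a pole of at least the same
order. Hence $\deg f_\nu\leq\sum_i\deg b_{i,\nu}$, and so $f\in M(e,h)$.
QED

\medskip

The following lemma is where we use that our curves are rational.

\begin{lem} \label{disjoint}
The fields $M(e,h)$ and $M(qe,qh)$ are linearly disjoint over their common
subfield $M(qe,h)$.
\end{lem}
{\em Proof} Let $f_1,\ldots,f_s\in M(e,h)$ be linearly dependent over
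$M(qe,qh)$. We need to show that they are linearly dependent over
$M(qe,h)$. Choose $a$ that works for the $f_i$ and for the coefficients of
a non-trivial relation. Put $t=u^{e_\nu/a}$. For almost all $\nu$ the
functions $f_{i,\nu}$ lie in $k(t)$, have degree at most $ah_\nu$, and are
linearly dependent over $k(t^{q_\nu})$.

Multiplying the $f_{i,\nu}$ by the product of their denominators we obtain
polynomials $g_i\in k[t]$ with $\deg g_i\leq sah_\nu$. Write
$$g_i=\sum_{j=0}^{q_\nu-1}t^jg_{ij},\quad g_{ij}\in k[t^{q_\nu}].$$
Then $\deg g_{ij}\leq sah_\nu$. Elements $b_i\in k(t^{q_\nu})$ satisfy
$\sum_i b_if_{i,\nu}=0$ if and only if $\sum_i b_ig_{ij}=0$ for all $j$.
This linear system in $s$ unknowns has a non-zero solution. By Cramer's
rule it has a non-zero solution in which each $b_i$ is either zero or, up
to sign, a minor of the matrix $(g_{ij})$ of order less than $s$ (the
empty minor being $1$). Then $b_i\in k(u^{q_\nu e_\nu/a})$ and
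$\deg b_i\leq s^2ah_\nu$. As $\nu$ varies these solutions give a
non-trivial relation over $M(qe,h)$. QED

\medskip

\noindent{\em Proof of Theorem \ref{span}} Suppose that no $q_0$ exists.
Then there are powers $q_\nu\to\infty$ of $p$, sparse maps $\Phi_\nu$ and
$\Psi_\nu$, and solutions $x_\nu\in k(u)^n$ of the corresponding equations
(\ref{eqs}) with $\rk_k(x_\nu)>N$. We can assume that some coordinate of
$x_\nu$ equals $1$. In the ultrapower we obtain $(C,2N)$-sparse maps
$\Phi$ and $\Psi$ over $\bk$, and a vector $x\in\Om^n$ with a coordinate
equal to $1$, such that
$$\Phi(x\otimes\sigma x)=0,\quad\Psi(x\otimes x)=0,\quad\rk_\bk(x)>N.$$
We claim that for each $i=0,\ldots,4C$ there is a field $M=M(e,h)$ with
\begin{equation}
\rk_M(x)\leq d_i,\quad\trdeg_M(x)\geq i. \label{claim}
\end{equation}
For $i=4C$ this contradicts Proposition \ref{quadric}, applied with $\bk$
in place of $k$. Thus the claim implies the theorem.

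For $i=0$ take $e_\nu=1$, and let $h_\nu$ be the largest degree of a
coordinate of $x_\nu$. Then $x\in M(e,h)^n$, so (\ref{claim}) holds. Now
suppose that $M$ satisfies (\ref{claim}) for some $i<4C$. We pass to $i+1$
in three steps.

\smallskip

{\it Step} 1. Let $f_1,\ldots,f_s\in M$ be the entries of the reduced
echelon basis of $V_M(x)$. They are not all in $\bk$, since
$\rk_M(x)\leq N<\rk_\bk(x)$. Hence for almost all $\nu$ there is a largest
$e_\nu\in p^\Z$ such that all the $f_{j,\nu}$ lie in $k(u^{e_\nu})$, and
$h_\nu=\max_j\deg f_{j,\nu}$ is positive. For these new sequences the
field $M(e,h)$ contains the $f_j$. It is contained in $M$ because the
$f_j$ lie in $M$. Therefore
$$\rk_{M(e,h)}(x)=\rk_M(x)\leq d_i.$$
Since $q_\nu\to\infty$, the choice of $e$ and $h$ shows that neither
$M(qe,h)$ nor $M(e,h/q)$ contains all the $f_j$. Thus the rank of $x$ over
each of these two subfields of $M$ is strictly greater than $\rk_M(x)$.

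\smallskip

{\it Step} 2. Apply Proposition \ref{product} with $y=\sigma x$, $d=d_i$
and
$$M_0=M(qe,h),\quad M_1=M(e,h),\quad M_2=M(qe,qh).$$
The conditions on the fields hold by Lemmas \ref{regular} and
\ref{disjoint}. We have $\rk_{M_2}(\sigma x)=\rk_{M_1}(x)\leq d_i$ by
(\ref{shift}), and $(2Cd_i+1)d_i=d_{i+1}+d_i\leq 2N$. We conclude that $x$
or $\sigma x$ has rank at most $d_{i+1}$ over $M_0$. By (\ref{shift}) the
rank of $\sigma x$ over $M_0$ equals the rank of $x$ over $M(e,h/q)$.
Together with Step 1 this shows that one of the fields $M(qe,h)$ and
$M(e,h/q)$, call it $M'$, satisfies
\begin{equation}
M'\subset M,\quad \rk_M(x)<\rk_{M'}(x)\leq d_{i+1}. \label{step}
\end{equation}

{\it Step} 3. We have $\trdeg_{M'}(x)\geq\trdeg_M(x)$. Suppose that
equality holds. Then $M'(x)$ and $M$ are algebraically independent over
$M'$. The extension $M/M'$ is regular by Lemma \ref{regular}, and a
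regular extension is linearly disjoint from any extension that is
algebraically independent of it \cite[Ch. VIII, Thm. 4.12]{La}. Thus
$M'(x)$ and $M$ are linearly disjoint over $M'$, so that
$\rk_M(x)=\rk_{M'}(x)$. This contradicts (\ref{step}). Hence
$\trdeg_{M'}(x)\geq i+1$, and $M'$ satisfies (\ref{claim}) for $i+1$. QED

\medskip

We say that an irreducible projective variety $X$ has {\it property}
$\RC_m$ if there exist an irreducible variety $H$ and a rational map
$H\times\P^1\dashrightarrow X$ such that the induced map
$H\times(\P^1)^m\dashrightarrow X^m$ is dominant. This is not affected by
an extension of the algebraically closed ground field. Property $\RC_2$ is
rational connectedness \cite[Def. IV.3.2]{Ko}, and it follows from $\RC_m$
for any $m\geq 2$. If $X$ is rationally connected, then the pairs of
$k$-points lying in the image of a morphism $\P^1_k\to X$ are dense in
$X\times X$.

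\begin{cor} \label{notRC}
Let $q$, $\Phi$ and $\Psi$ be as in Theorem {\rm \ref{span}}. Put $l=N^4$,
and let $\beta_1,\ldots,\beta_l$ be non-degenerate bilinear forms on
$k^n$. Let $X\subset\P^{n-1}$ be an irreducible closed subvariety of
dimension at least $n/2$ whose points satisfy $(\ref{eqs})$ and
$$\beta_j(x,x^{(p^j)})=0,\quad j=1,\ldots,l.$$
Then $X$ is not rationally connected.
\end{cor}
{\em Proof} Let $Y_j\subset X\times X$ be the closed subset given by
$\beta_j(x,y^{(p^j)})=0$. If $Y_j=X\times X$, then the subspace
$L\subset k^n$ spanned by $X$ is orthogonal to $L^{(p^j)}$ with respect to
$\beta_j$. This is impossible, since both spaces have dimension greater
than $n/2$. Thus $Y_1\cup\ldots\cup Y_l$ is a proper closed subset of
$X\times X$. It is enough to show that it contains every pair of points in
the image of a morphism $\P^1\to X$.

Represent the morphism by $x\in k(u)^n$. By Theorem \ref{span} we can
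write $x=\sum_{a=1}^d f_aw_a$, where $d\leq N$, $w_a\in k^n$, and the
functions $f_a$ are linearly independent over $k$. After a change of basis
their orders $\alpha_a$ at $u=0$ are pairwise distinct. There are fewer
than $N^4$ numbers of the form
$$(\alpha_a-\alpha_{a'})/(\alpha_{b'}-\alpha_b),\quad b\not=b'.$$
Choose $j\leq l$ such that $p^j$ is not one of them. Then the $d^2$
functions $f_af_b^{p^j}$ have pairwise distinct orders at $u=0$, and so
are linearly independent. The identity
$$0=\beta_j(x,x^{(p^j)})=\sum_{a,b}\beta_j(w_a,w_b^{(p^j)})\,f_af_b^{p^j}$$
now gives $\beta_j(w_a,w_b^{(p^j)})=0$ for all $a$ and $b$. The image of
our morphism lies in the projective span of the $w_a$, so any pair of its
points belongs to $Y_j$. QED

\section{Rational curves through general points} \label{s3}

In this section we fix integers $m\geq 2$ and $r\geq 1$, a power $q>1$ of
$p$, and integers $e_1,\ldots,e_s\geq 2$. A {\it system} $\pi$ on a
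finite-dimensional $k$-vector space $E$ consists of forms $F_1,\ldots,F_s$
of degrees $e_1,\ldots,e_s$, which we call its ordinary forms, together
with $r$ $q$-bics. The systems on $E$ form a vector space $\sP(E)$. We
write $X_\pi$ for the subscheme that $\pi$ defines in the projective space
of lines in $E$. A $q$-bic is uniquely written as $B(x,x)$, where
$B(x,y)=\sum a_{ij}x_iy_j^q$. For fixed $x$ the function $B(x,y)^{1/q}$ is
a linear form in $y$.

Let $\Lambda=\{1,\ldots,m\}^2$. The elements $(i,i)$ of $\Lambda$ are
called diagonal, and $\Lambda'$ is the set of the remaining elements.
Introduce variables $z_\lambda$ for $\lambda\in\Lambda$. For
$v=(v_\lambda)\in E^\Lambda$ let
$$\rho_\pi(v)\in\sP(k^\Lambda)$$
be the system obtained by substituting $\sum z_\lambda v_\lambda$ into the
forms of $\pi$.

Suppose that $w\in E^\Lambda$ satisfies $\rho_\pi(w)=0$. We attach to $w$
the following linear forms in $y\in E$:

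\smallskip

(a) for each ordinary form $F$ of $\pi$, of degree $e$, the coefficients
of all the monomials of degree $e-1$ in the polynomial
$(\partial_yF)(\sum z_\lambda w_\lambda)$, where $\partial_y$ is the
derivative in the direction $y$;

(b) for each $q$-bic $B$ of $\pi$ and each $\lambda\in\Lambda$, the forms
$B(y,w_\lambda)$ and $B(w_\lambda,y)^{1/q}$.

\smallskip

\noindent Their total number is
\begin{equation}
n_1=2m^2r+\sum_{i=1}^s\binom{m^2+e_i-2}{e_i-1}, \label{n1}
\end{equation}
which does not depend on $q$.

\begin{defi}
A {\rm free frame} for $\pi$ is an element $w\in E^\Lambda$ such that
$\rho_\pi(w)=0$ and the $n_1$ linear forms in {\rm (a)} and {\rm (b)} are
linearly independent.
\end{defi}

Let us compute the differential of $\rho_\pi$ at $w$ on a tangent vector
$(y_\mu)\in E^\Lambda$. Its components corresponding to an ordinary form
$F$ and to a $q$-bic $B$ are, respectively,
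\begin{equation}
\sum_\mu z_\mu\,(\partial_{y_\mu}F)\Big(\sum_\lambda z_\lambda w_\lambda\Big)
\quad\hbox{and}\quad
\sum_{\mu,\lambda}B(y_\mu,w_\lambda)\,z_\mu z_\lambda^q. \label{diff}
\end{equation}
If $w$ is free, then the values of the forms (a) and (b) on each $y_\mu$
can be prescribed arbitrarily. In particular, the differential of
$\rho_\pi$ at $w$ is surjective.

\begin{prop} \label{connect}
If $\pi$ has a free frame and $X_\pi$ is smooth and connected, then
$X_\pi$ has property $\RC_m$.
\end{prop}
{\em Proof} Write $\sP(k^\Lambda)=T_0\oplus T$, where $T_0$ is spanned by
the monomials in the diagonal variables $z_{ii}$, and $T$ is spanned by
the monomials involving some $z_\mu$ with $\mu\in\Lambda'$. Decompose
$\rho_\pi=\tau_0+\tau$ accordingly. Then $\tau_0(v)$ depends only on the
vectors $v_{ii}$. Each coordinate of $\tau(v)$ is homogeneous of positive
degree in $(v_\mu)_{\mu\in\Lambda'}$.

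Let $I$ be the $m$-th power of the affine cone over $X_\pi$ with its
vertex removed. It is smooth and irreducible. Consider the morphism
$$\Theta:I\times E^{\Lambda'}\to I\times T,\quad
v\mapsto\big((v_{ii}),\tau(v)\big),$$
where the factor $I$ parametrises $(v_{11},\ldots,v_{mm})$. Let $w$ be a
free frame. Its vectors are non-zero by (b), so $w$ is a point of
$I\times E^{\Lambda'}$.

\smallskip

{\it Step} 1. The fibre of $\Theta$ through $w$ is defined in
$E^{\Lambda'}$ by $\dim T$ equations. Among them are the equations
$B(w_{ii},v_\mu)=0$, which come from the monomials $z_{ii}z_\mu^q$ of the
$q$-bics. Replace these by the linear equations
$B(w_{ii},v_\mu)^{1/q}=0$; this does not change the underlying set. The
differentials at $w$ of the resulting $\dim T$ equations are the forms
$B(w_{ii},y_\mu)^{1/q}$ and the coefficients of the expressions
(\ref{diff}), where now $\mu$ runs through $\Lambda'$. Since $w$ is free,
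the first expression in (\ref{diff}) can be made equal to any form of the
same degree as $F$ in the ideal generated by the $z_\mu$ with
$\mu\in\Lambda'$. This can be done for all $F$ at once, with arbitrary
values of $B(y_\mu,w_\lambda)$ and $B(w_{ii},y_\mu)^{1/q}$ for all $B$.
Thus the differentials are linearly independent, and the fibre has
dimension $\dim E^{\Lambda'}-\dim T$ at $w$.

A morphism of smooth varieties is flat at a point where the dimension of
the fibre is the difference of the dimensions of the source and the target
\cite[Thm. 23.1]{Ma}. Hence $\Theta$ is flat, and so open, near $w$. Its
image contains an open neighbourhood of $((w_{ii}),0)$. It follows that
for all $(v_{ii})$ in a dense open subset $I^\circ\subset I$ the image of
the map
$$E^{\Lambda'}\to T,\quad (v_\mu)\mapsto\tau(v),$$
contains a neighbourhood of $0$. By homogeneity this image is invariant
under an action of $k^*$ on $T$ with positive weights. Therefore the map
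is surjective.

\smallskip

{\it Step} 2. For $i\not=j$ the binomials
\begin{equation}
z_{ii}z_{jj}-z_{ij}z_{ji},\qquad z_{ii}z_{jj}^q-z_{ij}z_{ij}^q
\label{binom}
\end{equation}
vanish under the substitution $z_{ab}=t_at_b^q$. Note that the second one
is a $q$-bic.

Fix $(v_{ii})\in I^\circ$. This determines $\tau_0(v)$. Since each
$v_{ii}$ is a zero of $\pi$, no pure power of a variable occurs in
$\tau_0(v)$. Thus each monomial occurring in an ordinary form of
$\tau_0(v)$ has a factor $z_{ii}z_{jj}$ with $i\not=j$. Replace one such
factor by the first binomial in (\ref{binom}). Each monomial occurring in
a $q$-bic of $\tau_0(v)$ is $z_{ii}z_{jj}^q$ with $i\not=j$. Replace it by
the second binomial. We obtain a system $\tau_0(v)+\xi$, with $\xi\in T$,
which vanishes under the substitution $z_{ab}=t_at_b^q$.

By Step 1 we can choose $(v_\mu)_{\mu\in\Lambda'}$ so that $\tau(v)=\xi$.
Then all the forms of $\pi$ vanish on
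\begin{equation}
\sum_{i,j}t_it_j^q\,v_{ij} \label{param}
\end{equation}
identically in $t_1,\ldots,t_m$. The points $v$ with this property form a
closed subset of $I\times E^{\Lambda'}$ whose image in $I$ contains
$I^\circ$. Let $H$ be an irreducible component of this subset that
dominates $I$.

Choose distinct $u_1,\ldots,u_m\in k$ and polynomials $t_i(u)$ such that
$t_i(u_j)=\delta_{ij}$. Substituting them into (\ref{param}) we obtain a
rational map $H\times\P^1\dashrightarrow X_\pi$. It is defined at
$(v,u_i)$, and sends this point to the class of $v_{ii}$. Hence the
induced map to $X_\pi^m$ is dominant. QED

\begin{prop} \label{codim}
The systems that have a free frame form an open subset of $\sP(E)$, whose
formation commutes with algebraically closed extensions of $k$. If
$\dim E\geq c(m^2+n_1)$, then its complement has codimension at least $c$.
\end{prop}
{\em Proof} Let $J\subset\sP(E)\times E^\Lambda$ be the closed subscheme
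given by $\rho_\pi(w)=0$. Freeness means that the matrix of the forms (a)
and (b) has rank $n_1$. Raising all the entries to the power $q$ does not
change the rank, and turns them into polynomials in $(\pi,w)$. So the free
frames form an open subscheme of $J$. It is smooth over $\sP(E)$, because
the differential of $\rho_\pi$ at a free frame is surjective. Its image is
therefore open, which proves the first statement.

Let $\dim E\geq m^2+n_1$. Choose a system of coordinates on $E$, and name
$m^2$ of them $z_\lambda$. Let $w_\lambda$ be the corresponding basis
vectors. Consider the system whose ordinary forms and $q$-bics are
$$F=\sum_{\bf m}a_{F,{\bf m}}\,{\bf m}(z),\qquad
B=\sum_\lambda\big(b_{B,\lambda}\,z_\lambda^q+
z_\lambda\,c_{B,\lambda}^q\big).$$
Here ${\bf m}$ runs through the monomials of degree $\deg F-1$, and the
$n_1$ symbols $a_{F,{\bf m}}$, $b_{B,\lambda}$, $c_{B,\lambda}$ denote
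distinct coordinates other than the $z_\lambda$. Then $\rho_\pi(w)=0$, and
the linear forms (a) and (b) are precisely these $n_1$ coordinates. Thus
$w$ is free. This settles the case $c=1$.

In general write $E=E_1\oplus\ldots\oplus E_c$ with
$\dim E_i\geq m^2+n_1$. The restriction map $\sP(E)\to\prod_i\sP(E_i)$ is
linear and surjective. A free frame for the restriction of $\pi$ to $E_i$
is a free frame for $\pi$. Hence the systems without a free frame map into
a product of $c$ proper closed subsets, and so have codimension at least
$c$. QED

\section{Families of rationally connected varieties} \label{s4}

\begin{theo} \label{main}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let
$m\geq 2$ and $c\geq 1$ be integers. There exist an open neighbourhood $U$
of the origin in $\A^c_k$ and a smooth projective morphism $\sX\to U$ with
geometrically connected fibres such that

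{\rm (i)} the fibre over the origin is not rationally connected;

{\rm (ii)} every geometric fibre over $U\setminus\{0\}$ has property
$\RC_m$, and in particular is rationally connected.
\end{theo}
{\em Proof} Put $C=4m^2c$, define $N$ by (\ref{N}), and put $l=N^4$. Next
choose $r$ such that
$$r\geq l,\quad r>(4CN+1)(2N)^2,\quad
m^2r\geq m^2+\sum_{j=1}^l\binom{m^2+p^j-1}{p^j}.$$
Put $n=Cr$. Finally, choose a power $q>1$ of $p$ such that $q\geq q_0$,
where $q_0$ is given by Theorem \ref{span} for $C$, $n$ and $r$.

Let $\sP=\sP(k^n)$ be the space of systems consisting of $r$ $q$-bics and
$r+l$ ordinary forms, namely $r$ quadrics and one form of degree $p^j+1$
for each $j=1,\ldots,l$. By (\ref{n1}) we have
$$m^2+n_1=m^2+3m^2r+\sum_{j=1}^l\binom{m^2+p^j-1}{p^j}\leq 4m^2r=n/c.$$
Proposition \ref{codim} shows that the closed set $\Sigma\subset\sP$ of
systems without a free frame has codimension at least $c$.

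We now construct the special fibre. Consider the systems of the form
\begin{equation}
\Phi(x\otimes x^{(q)}),\quad\Psi(x\otimes x),\quad
\beta_j(x,x^{(p^j)}),\ \ j=1,\ldots,l, \label{special}
\end{equation}
where $\Phi,\,\Psi:k^n\otimes k^n\to k^r$ are linear maps and the
$\beta_j$ are bilinear forms. For any power $e>1$ of $p$ the map
$x\mapsto x\otimes x^{(e)}$ is a closed embedding of $\P^{n-1}$, being the
graph of a morphism followed by the Segre embedding. Its hyperplane
sections are the hypersurfaces defined by $e$-bics. By repeated
application of Bertini's theorem, a general system (\ref{special}) defines
a smooth complete intersection of dimension $n-1-2r-l$. As $n\geq 16r$ and
$l\leq r$, this dimension is at least $n/2$. In particular the complete
intersection is connected. By Lemma \ref{generic} we can also require that
$\Phi$ and $\Psi$ are $(C,2N)$-sparse, and that the $\beta_j$ are
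non-degenerate. Let $\pi_0\in\sP$ be such a system. By Corollary
\ref{notRC} the variety $X_{\pi_0}$ is not rationally connected.

We have $\dim\Sigma\leq\dim\sP-c$. Intersecting $\dim\sP-c$ general affine
hyperplanes through $\pi_0$ we obtain an affine subspace of dimension $c$
which contains $\pi_0$ and meets $\Sigma$ in a finite set. Identify it
with $\A^c_k$, taking $\pi_0$ as the origin. The systems that define a
smooth complete intersection form an open subset of $\A^c_k$ containing
the origin. Let $U$ be obtained from this subset by removing the points of
$\Sigma$ other than the origin. The varieties $X_\pi$ for $\pi\in U$ form
a smooth projective family with geometrically connected fibres, and (i)
holds. Every geometric point of $U\setminus\{0\}$ is a system with a free
frame, so (ii) follows from Proposition \ref{connect}. QED

\medskip

For $c=1$ we obtain a smooth projective scheme over $k[[t]]$ whose
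geometric generic fibre is rationally connected and whose closed fibre is
not. Larger values of $c$ give the following statement.

\begin{cor} \label{closed}
Let $S$ be an affine variety over $k$, and let $Z\subset S$ be a closed
subset. There exist an open set $S'\subset S$ containing $Z$ and a smooth
projective family over $S'$ with geometrically connected fibres, such that
a geometric fibre is rationally connected if and only if it does not lie
over $Z$.
\end{cor}
{\em Proof} Choose generators $f_1,\ldots,f_c$ of the ideal of $Z$. They
define a morphism $f:S\to\A^c_k$ with $f^{-1}(0)=Z$. Put $S'=f^{-1}(U)$,
and pull back the family of Theorem \ref{main}. QED

\medskip

\noindent{\bf Remark 1} The fibre over the origin is rationally chain
connected, as is every specialisation of a rationally connected variety
\cite[Cor. IV.3.5]{Ko}. One can see directly why Proposition \ref{connect}
does not apply to it. The derivatives of a $p^j$-bic involve only the
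$p^j$-th powers of the variables, so some of the linear forms (a) vanish.
Hence a system (\ref{special}) has no free frame.

\medskip

\noindent{\bf Remark 2} The dimension of our fibres is very large, since
$N$ is doubly exponential in $C$ and $r$ is exponential in $N^4$. The
proof of Theorem \ref{span} gives no explicit value of $q_0$.

\medskip

\noindent{\bf Remark 3} Sparseness is an open condition, so Theorem
\ref{span} applies to the fibres over all $k$-points in a neighbourhood of
the origin. In these fibres no rational curve passes through $N+1$
linearly independent points. They are therefore neither unirational nor
separably rationally connected, and our examples do not answer the
following question.

\medskip

\noindent{\bf Question}. Is a smooth specialisation of a unirational
variety, or of a separably rationally connected variety, always rationally
connected?

\begin{thebibliography}{99}

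\bibitem{BCZ} C. Bachoc, A. Couvreur and G. Z\'emor. Towards a function
field version of Freiman's theorem. {\it Algebr. Comb.} {\bf 1} (2018),
501--521.

\bibitem{Ca} F. Campana. Connexit\'e rationnelle des vari\'et\'es de Fano.
{\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 25} (1992), 539--545.

\bibitem{Ch1} R. Cheng. $q$-bic hypersurfaces and their Fano schemes.
arXiv:2307.06160.

\bibitem{Ch2} R. Cheng. Profiles, linear spaces, and unirationality of
complete intersections. arXiv:2508.08395.

\bibitem{Chu} B. Church. Obstructions to unirationality for
product-quotient surfaces over $\overline{\mathbb F}_p$. Preprint, 2025.

\bibitem{Hr} E. Hrushovski. The elementary theory of the Frobenius
automorphisms. arXiv:math/0406514.

\bibitem{Ko} J. Koll\'ar. {\it Rational curves on algebraic varieties.}
Springer, 1996.

\bibitem{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori. Rationally connected
varieties. {\it J. Algebraic Geom.} {\bf 1} (1992), 429--448.

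\bibitem{La} S. Lang. {\it Algebra.} Revised third edition. Springer, 2002.

\bibitem{Ma} H. Matsumura. {\it Commutative ring theory.} Cambridge
University Press, 1986.

\bibitem{RW} E. Riedl and M. Woolf. Rational curves on complete
intersections in positive characteristic. arXiv:1609.05958.

\bibitem{RR} A. Robinson and P. Roquette. On the finiteness theorem of
Siegel and Mahler concerning Diophantine equations. {\it J. Number Theory}
{\bf 7} (1975), 121--176.

\bibitem{Sa} P. Samuel. Compl\'ements \`a un article de Hans Grauert sur
la conjecture de Mordell. {\it Publ. Math. IH\'ES} {\bf 29} (1966), 55--62.

\bibitem{Sh1} M. Shen. Foliations and rational connectedness in positive
characteristic. arXiv:0906.0818.

\bibitem{Sh2} M. Shen. Rational curves on Fermat hypersurfaces.
arXiv:1111.5657.

\bibitem{Shi} T. Shioda. An example of unirational surfaces in
characteristic $p$. {\it Math. Ann.} {\bf 211} (1974), 233--236.

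\bibitem{TV} T. Tao and V. Vu. {\it Additive combinatorics.} Cambridge
University Press, 2006.

\bibitem{WW} J. Waldron and J. Witaszek. An irregular smooth Fano fourfold
in positive characteristic. arXiv:2609.29924.

\end{thebibliography}

\end{document}
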